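\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\KL}{\mathsf{D}}
\newcommand{\OU}{\mathsf{O}}
\newcommand{\proj}{\mathsf{P}}
\newcommand{\rev}{\mathsf{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\pen}{pen}
\DeclareMathOperator{\vis}{vis}
\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Cov}{Cov}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}

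\begin{document}

\title[Gaussian random projections of arbitrary sets]{Gaussian random projections of arbitrary sets: Kinematic formulae and min-max theorems without convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The convex Gaussian min-max theorem, and the kinematic formulae derived from it, reduce a problem about a Gaussian matrix $G$ to one about Gaussian vectors. Without convexity the reduction gives only a bound. We prove a two-sided reduction that needs no convexity, product structure or symmetry, and that allows any fixed number of alternating maxima and minima. The optimal value equals, to leading order, that of an auxiliary problem in which $G$ is replaced by a matrix of bounded rank. The law of this matrix is optimized under an explicit information penalty computed from Gaussian vectors. Applications include a kinematic formula for the distance between $GK$ and $L$ for arbitrary sets $K$ and $L$, the value of Gordon's min-max problem with matrix variables on arbitrary sets, and the radius within which $GK$ covers a given set.

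The proofs rest on two results. First, every solution of such a problem can be planted quietly once boundedly many vectors are added to it. Second, the relative entropy of a planted model with an arbitrary prior is the value of a finite-dimensional game.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Main results}\label{sec:main}

\subsection{The problem and motivating questions}
Let $G\in\R^{m\times n}$ have i.i.d.\ $\mathcal N(0,1)$ entries. Throughout,
\[
N\equiv m+n,\qquad Z\equiv G/\sqrt N,\qquad \gamma\equiv\Law(Z).
\]
We write $|\cdot|$ for the Euclidean or Frobenius norm and $\|\cdot\|$ for the operator norm.

For closed convex cones $K\subset\R^n$ and $L\subset\R^m$, Han and Ren \cite{HR} showed that $GK$ begins to meet $L$ when the statistical dimensions satisfy $\delta(K)+\delta(L)\approx m$. This is the Gaussian counterpart of the kinematic formula of \cite{ALMT}. Their tool is the comparison between
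\begin{equation}\label{eq:gordon}
\min_{u\in S_1}\max_{v\in S_2}\big\{\ip{v}{Zu}+Q(u,v)\big\}
\end{equation}
and a problem involving two Gaussian vectors. One direction of this comparison is Gordon's inequality \cite{Gor}. The other needs convexity \cite{Sto,TOH}. Discrete alphabets, sparsity constraints and non-convex losses fall outside its scope, and for them Gordon's bound is in general not sharp.

\begin{question}\label{q1}
What is the value of \eqref{eq:gordon} for arbitrary $S_1,S_2,Q$? In particular, what replaces $\delta(K)+\delta(L)\approx m$ for arbitrary sets?
\end{question}

Many geometric statements have further quantifiers. For instance, the Dvoretzky--Milman theorem says that \emph{for every} point of a ball \emph{there is} a preimage in $K$.

\begin{question}\label{q2}
Is there a reduction to Gaussian vectors for problems with several alternating maxima and minima?
\end{question}

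We answer both questions to leading order in $N$.

\subsection{Some heuristics}
One can manufacture a solution of $Zu=y$ by drawing $(u,y)$ first and then drawing $Z$ subject to this constraint. If the resulting matrix is close to $\gamma$ in relative entropy, the planting is called \emph{quiet}, and a true Gaussian matrix has an approximate solution too. Planting the solution alone is usually not quiet, because a true solution is accompanied by other vectors, such as dual variables and centers of clusters. We show that boundedly many accompanying vectors always suffice. Deciding whether a planting is quiet is a Bayesian inference problem, which can be solved without replica symmetry breaking.

\subsection{Min-max theorems without convexity: main results}

\subsubsection{The auxiliary problem}
A \emph{configuration of order $k$} is a pair $W=(\alpha,\beta)$ with
\[
\alpha=[Y,V]\in\R^{m\times 2k},\quad \beta=[X,H]\in\R^{n\times 2k},\quad X^\top X=V^\top V=I_k,\quad \|Y\|,\|H\|\le 2 .
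\]
With $\proj^\perp_X$ the projection onto the orthogonal complement of the columns of $X$, put
\begin{equation}\label{eq:AW}
A_W\equiv\alpha\beta^\top=YX^\top+VH^\top,\qquad \iota_W(B)\equiv A_W+\proj_V^\perp B\,\proj_X^\perp .
\end{equation}
For $k=1$ and Gaussian $Y,H$, the number $V^\top A_WX=\ip{Y}{V}+\ip{H}{X}$ is Gordon's auxiliary process.

Let $\rho$ be a law on configurations of order $k$. Split $2k\times2k$ matrices into $k\times k$ blocks, and let $J_1=\mathrm{diag}(I_k,0)$ and $J_2=\mathrm{diag}(0,I_k)$. For positive semidefinite $q,p$ with $q_{11}\prec I$ and $p_{22}\prec I$, draw $W\sim\rho$ and observe
\begin{equation}\label{eq:channel}
\begin{aligned}
g&=\sqrt N\alpha q^{1/2}+g^\circ\,(I-q^{1/2}J_1q^{1/2})^{1/2},\\
h&=\sqrt N\beta p^{1/2}+h^\circ\,(I-p^{1/2}J_2p^{1/2})^{1/2},
\end{aligned}
\end{equation}
where $g^\circ\in\R^{m\times2k}$ and $h^\circ\in\R^{n\times2k}$ are independent and standard Gaussian. Let $L^\rho_{q,p}$ be the density of $(g,h)$ with respect to the standard Gaussian measure, and set
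\[
\psi_W(q,p)\equiv N^{-1}\E\big[\log L^\rho_{q,p}(g,h)\,\big|\,W\big].
\]
Fix $\kappa\in(0,1)$ and $T\in\mathbb N$, and put $M\equiv7/(1-\kappa)$. Define
\begin{equation}\label{eq:Gamma}
\Gamma(\psi)\equiv\max_{q_1}\min_{p_1}\cdots\max_{q_T}\min_{p_T}
\bigg\{\psi\Big(\frac\kappa T\sum_{j}q_j,\frac\kappa T\sum_{j}p_j\Big)-\frac{\kappa}{2T}\sum_{j}\tr(q_jp_j)\bigg\},
\end{equation}
where $0\preceq q_j,p_j\preceq MI$, $(q_j)_{11}\preceq I$ and $(p_j)_{22}\preceq I$. The \emph{penalty} of $\rho$ is
\[
\pen(\rho)\equiv\big(2\,\E_{W\sim\rho}\Gamma(\psi_W)\big)_+^{1/2}.
\]
It involves only $4k$ Gaussian vectors.

In Theorems \ref{thm:one} and \ref{thm:nested} and in Section \ref{sec:app}, we fix $\eps\in(0,1/2)$ and take $\kappa=1-\eps^2$. The phrase \emph{for large parameters} means
\[
k\ge k_0(\eps,d,\ell),\qquad T\ge T_0(\eps,k),\qquad m\wedge n\ge n_0(\eps,d,\ell,k),
\]
where $d$ and $\ell$ are the size and depth defined below ($\ell=1$ in Theorem \ref{thm:one}). The thresholds do not depend on the sets or on the objective. Suprema and infima over $\rho$ run over finitely supported laws of a pair $(x,W)$, with $W$ of a fixed order at most $k$. The penalty is that of the law of $W$.

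\subsubsection{A Gaussian min-max theorem for arbitrary sets}

\begin{theorem}\label{thm:one}
Let $S$ be any non-empty set of pairs $x=(u,w)\in\R^{n\times d}\times\R^{m\times d}$ with $|u|^2+|w|^2\le1$. For $x\in S$ let $F_x:\R^{m\times d}\times\R^{n\times d}\to\R$ be $1$-Lipschitz, and suppose $\sup_xF_x(0,0)<\infty$. There is a universal constant $C$ such that, for large parameters,
\[
\Big|\E\sup_{x\in S}F_x(Zu,Z^\top w)-\sup_\rho\Big\{\E_\rho F_x(A_Wu,A_W^\top w)-\pen(\rho)\Big\}\Big|\le C\eps .
\]
Here $\rho$ is restricted to laws under which $x\in S$, $\proj_X^\perp u=0$ and $\proj_V^\perp w=0$.
\end{theorem}

No regularity of $x\mapsto F_x$ is assumed. The inner maximum in \eqref{eq:gordon} is a Lipschitz function of $Zu$, so the theorem answers Question \ref{q1}.

\subsubsection{Arbitrarily many alternations}
Let $\mathscr G_0(d)$ consist of the functions $B\mapsto F(Bu,B^\top w)$ with $u,w,F$ as above. Let $\mathscr G_\ell(d)$ consist of all maxima and all minima of at most $e^{dN}$ members of $\mathscr G_{\ell-1}(d)$. We call $\ell$ the \emph{depth} and $d$ the \emph{size}. After passing to nets, these classes contain all nested problems over arbitrary subsets of unit balls whose objective is Lipschitz in the variables and in their images under $B$ and $B^\top$.

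Each class is stable under $\Phi\mapsto\Phi\circ\iota_W$, and its members are $1$-Lipschitz for $\|\cdot\|$. For $\Phi\in\mathscr G_0(d)$ put $\mathfrak A(\Phi)\equiv\E\Phi(Z)$. This is an expectation over the Gaussian vectors $(Zu,Z^\top w)$. Define recursively
\begin{equation}\label{eq:rec}
\begin{aligned}
\mathfrak A\big(\max_x\Phi_x\big)&\equiv\sup_\rho\big\{\E_\rho\,\mathfrak A(\Phi_x\circ\iota_W)-\pen(\rho)\big\},\\
\mathfrak A\big(\min_x\Phi_x\big)&\equiv\inf_\rho\big\{\E_\rho\,\mathfrak A(\Phi_x\circ\iota_W)+\pen(\rho)\big\}.
\end{aligned}
\end{equation}

\begin{theorem}\label{thm:nested}
There is a universal constant $C$ such that, for large parameters,
\[
|\E\Phi(Z)-\mathfrak A(\Phi)|\le C\ell\eps\qquad\text{for every }\Phi\in\mathscr G_\ell(d).
\]
\end{theorem}

This answers Question \ref{q2}. Both theorems also describe typical values, since the optimum deviates from its mean by more than $\sqrt{2t/N}$ with probability at most $2e^{-t}$.

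\subsubsection{Quiet planting}
Write $\KL(\mu|\nu)$ for relative entropy \emph{divided by $N$}. With $Z,Z'\sim\gamma$ and $W\sim\rho$ independent, the \emph{planted law} is
\[
\nu_\rho\equiv\Law\big(\sqrt\kappa\,\iota_W(Z)+\sqrt{1-\kappa}\,Z'\big).
\]

\begin{theorem}\label{thm:plant}
For all $b,d,\ell,\eps$ and $\kappa\in(0,1)$ there is $k_0$ such that the following holds when $m\wedge n\ge k_0$. Let $\Xi$ have law $\gamma$ conditioned on $\|\Xi\|\le2$. Let $x$ take at most $e^{bN}$ values and be coupled with $\Xi$ in any way, and let $\Phi_x\in\mathscr G_\ell(d)$. Then there is a random configuration $W$ of a fixed order at most $k_0$, coupled with $(x,\Xi)$, such that $\iota_W(\Xi)=\Xi$ and, for an independent $Z$,
\[
\E\big|\Phi_x(\iota_W(Z))-\Phi_x(\Xi)\big|\le\eps,\qquad \KL(\nu_{\Law(W)}|\gamma)\le\eps .
\]
If $\ell=0$, the frames $X,V$ can be taken to span the columns of the matrices $u,w$ in $\Phi_x$.
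\end{theorem}

\begin{theorem}\label{thm:RS}
For all $k,\eps$ and $\kappa\in(0,1)$ there are $T_0,N_0$ such that, if $T\ge T_0$ and $N\ge N_0$, every law $\rho$ on configurations of order $k$ satisfies
\[
\big|\KL(\nu_\rho|\gamma)-\E_{W\sim\rho}\Gamma(\psi_W)\big|\le\eps .
\]
\end{theorem}

The generality has a price. Our error is $o(\sqrt N)$ on the scale of $G$, with no rate, whereas the convex theory has error $O(1)$. Also, the auxiliary problem is variational in dimension $N$, and we do not claim that it reduces to finitely many scalar equations.

\subsubsection{Connections to earlier work}
The convex theorem was recently extended to matrix variables in \cite{GMH}. For non-convex matrix variables, Bosch \cite{Bos} proves a one-sided inequality and notes that existing results do not supply a matching bound. Stojnic \cite{Sto2} describes lifted versions of Gordon's bound through stationarity conditions.

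The closest exact results concern a single Gibbs measure with a product or spherical reference measure. They cover non-convex multi-species and vector spin glasses \cite{CIM,CM1,BM,CHI} and perceptrons with a separable potential \cite{OAI,CM2}. In those models they give formulae that are more explicit than ours. The un-inverted Parisi formula \cite{Mou1} is, like Theorem \ref{thm:one}, a supremum over laws. We are not aware of a published two-sided formula for \eqref{eq:gordon} on arbitrary sets, or for nested problems in this generality.

\subsection{Organization}
Section \ref{sec:app} gives applications, and Section \ref{sec:prelim} outlines the method and collects tools. Section \ref{sec:query} proves a lower bound by matrix-vector queries. Theorems \ref{thm:plant} and \ref{thm:RS} are proved in Sections \ref{sec:plant} and \ref{sec:RS}. The remaining statements follow in Section \ref{sec:final}.

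\subsection{Some further notation}
$B_n(R)$ is the Euclidean ball of radius $R$ in $\R^n$, and $B_n=B_n(1)$. We write $\mathsf W_2$ for the Wasserstein distance induced by $|\cdot|$. The matrices $Z,Z',Z''$ are independent with law $\gamma$, and are independent of everything introduced before them. The constant $C$ may change from line to line.

\section{Applications}\label{sec:app}

\subsection{Application I: A kinematic formula for arbitrary sets}
For non-empty $K\subset B_n$ and $L\subset\R^m$, define
\[
\mathfrak d(K,L)\equiv\inf_\rho\big\{\E_\rho\dist(A_Wu,L)+\pen(\rho)\big\},
\]
where $u\in K$ and $\proj_X^\perp u=0$ under $\rho$.

\begin{corollary}\label{cor:kin}
For large parameters and all $t>0$,
\[
\Prob\Big(\big|\dist(ZK,L)-\mathfrak d(K,L)\big|>C\eps+\sqrt{2t/N}\Big)\le2e^{-t}.
\]
\end{corollary}

Thus $ZK$ misses $L$ with high probability when $\mathfrak d(K,L)$ is bounded away from zero, and it comes close to $L$ when $\mathfrak d(K,L)$ is small. For a cone one uses its intersection with the sphere. Then $\mathfrak d$ takes the place of the quantity $(\sqrt{m-\delta(L)}-\sqrt{\delta(K)})_+/\sqrt N$ of \cite{HR}. Exact intersection cannot be asserted in general, since replacing $K$ by a fine finite net usually destroys it.

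\subsection{Application II: Gordon's problem with matrix variables}

\begin{corollary}\label{cor:gordon}
Let $S_1\subset\R^{n\times d}$ and $S_2\subset\R^{m\times d}$ be non-empty subsets of the Frobenius unit balls, and let $Q:S_1\times S_2\to\R$ be bounded. For large parameters, $\E\inf_{u\in S_1}\sup_{v\in S_2}\{\ip{v}{Zu}+Q(u,v)\}$ is within $C\eps$ of
\[
\inf_\rho\Big\{\E_\rho\sup_{v\in S_2}\big\{\ip{v}{A_Wu}+Q(u,v)\big\}+\pen(\rho)\Big\},
\]
where $u\in S_1$ and $\proj_X^\perp u=0$ under $\rho$.
\end{corollary}

This includes the minimum of any Lipschitz empirical risk with Gaussian design over any bounded parameter set.

\subsection{Application III: Covering by a random projection}
Inclusions of Dvoretzky--Milman type are usually proved through support functions, which see only the convex hull of $ZK$. The next result concerns $ZK$ itself, in proportional dimension.

\begin{corollary}\label{cor:cover}
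Let $K\subset B_n$ and $L\subset B_m(R)$ be non-empty, with maximal $\eps$-separated subsets $K',L'$. Put $\Phi(B)=\max_{y\in L'}\min_{u\in K'}|y-Bu|$. For large parameters, now also depending on $R$, and all $t>0$,
\[
\Prob\Big(\Big|\sup_{y\in L}\dist(y,ZK)-\mathfrak A(\Phi)\Big|>C\eps+\sqrt{2t/N}\Big)\le2e^{-t}.
\]
\end{corollary}

\section{Overview of the proof and preliminaries}\label{sec:prelim}

\subsection{Brief review of related methods}
Quiet planting comes from \cite{AC,KZ}, and conditioning on a few adaptively chosen vectors from \cite{Bol}. Our closure operation is an entropy increment argument, in the spirit of presampling \cite{Unr} and of the closures in the zero-one law of \cite{SS}. Section \ref{sec:query} uses the scheme of querying influential variables from \cite{AA}, and an idea from \cite{Sub}: many nearly orthogonal solutions make an optimum very stable. Related reductions of low-degree estimators to message passing appear in \cite{MW}. Section \ref{sec:RS} adapts adaptive interpolation \cite{BaM} and the Hamilton--Jacobi approach to inference \cite{Mou2}, with a game representation as in \cite{ES}. We use these works only for their ideas.

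\subsection{Our method of proof}
Given a solution $x$, we query the matrix until further answers look Gaussian, and then resample the unqueried part. The key estimate is that resampling does not increase a maximum (Proposition \ref{prop:query}). Applied to the log-likelihood of the planted model, it shows that the planting is quiet. An induction on the depth, in which the next move is drawn from a posterior law, shows that resampling preserves all nested values. Finally, de Bruijn's identity gives an approximate Hamilton--Jacobi equation for the relative entropy, and \eqref{eq:Gamma} solves it.

\subsection{Some Gaussian tools}
Let $\lambda$ be a Gaussian measure with covariance at most $I/N$, and let $F$ be $1$-Lipschitz. Talagrand's inequality \cite{Tal} and Gaussian concentration state that
\begin{equation}\label{eq:T2}
\mathsf W_2^2(\mu,\lambda)\le2\KL(\mu|\lambda),\qquad
N^{-1}\log\int e^{NsF}d\lambda\le s\int Fd\lambda+\frac{s^2}2 .
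\end{equation}
We use freely the chain rule, convexity, data processing and the Gibbs variational principle for $\KL$, as well as $\E\|Z\|\le\sqrt2$ and $\Prob(\|Z\|>2)\le e^{-cN}$.

Let $\OU_\kappa$ be the Markov kernel $B\mapsto\sqrt\kappa B+\sqrt{1-\kappa}Z$, which we call \emph{smoothing}. It is reversible for $\gamma$, it contracts $\mathsf W_2$, and $\OU_\kappa\OU_{\kappa'}=\OU_{\kappa\kappa'}$. It moves $B$ by at most $(\|B\|+2)\sqrt{1-\kappa}$ in expected operator norm. By convexity of $\KL$,
\begin{equation}\label{eq:smooth}
\KL(\OU_\kappa\mu|\OU_\kappa\nu)\le\frac{\mathsf W_2^2(\mu,\nu)}{2(1-\kappa)} .
\end{equation}
If $U=\sum_ig_iU_i$ is a symmetric Gaussian matrix and $S=\E U^2$, Wick's formula gives
\begin{equation}\label{eq:wick}
\E\|U\|^4\le\E\tr U^4\le3\tr S^2\le3\|S\|\tr S .
\end{equation}

\subsection{Searches}
For $E=E_1\oplus E_2\subset\R^m\oplus\R^n$, put $\Pi_EB=\proj_{E_1}^\perp B\proj_{E_2}^\perp$ and $\rev_E=I-\Pi_E$. We say that $E$ has \emph{order $k$} if $\dim E_1=\dim E_2=k$. A \emph{search} on $B$ builds increasing subspaces of orders $1,2,\dots$, each a Borel function of the previous answers $\rev_EB$. Its outcome is $\tau=(E,A)$ with $A=\rev_EB$. Write
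\[
\iota_\tau(B)=A+\Pi_EB,\qquad\gamma_\tau=\Law(\iota_\tau(Z)\mid\tau).
\]
Under $\gamma$, the conditional law of the matrix given $\tau$ is $\gamma_\tau$. So for a search on a random matrix $\Xi$,
\begin{equation}\label{eq:chain}
\KL(\Law(\Xi)|\gamma)=\KL(\Law(\iota_\tau Z)|\gamma)+\E\,\KL(\Law(\Xi|\tau)|\gamma_\tau).
\end{equation}
If $\|B\|\le2$, choose orthonormal bases $V,X$ of $E_1,E_2$ and set $Y=BX$ and $H=\proj_X^\perp B^\top V$. This gives a configuration $W$ with $\iota_W=\iota_\tau$.

\subsection{A selection lemma}
Put $\widehat B=\big(\begin{smallmatrix}0&B\\B^\top&0\end{smallmatrix}\big)$. Let $\mathcal D$ be the set of positive semidefinite matrices on $\R^{m+n}$ with trace at most one. For $D\in\mathcal D$ let $\|B\|_D^2=\tr(\widehat BD\widehat B)\le\|B\|^2$. Let $\mathscr S$ be the class of functions $F$ such that for every $A$ there is $D\in\mathcal D$ with
\[
F(B)\ge F(A)-\|A-B\|_D\quad\text{for all }B.
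\]
Such functions are $1$-Lipschitz for $\|\cdot\|$. By Jensen's inequality, $\mathscr S$ is stable under soft maxima $N^{-1}\log\int e^{NF_i}\pi(di)$. It is also stable under composition with $\iota_\tau$. If $E$ has order $k$, a $1$-Lipschitz function of $\rev_EB$ lies in $\sqrt{2k}\,\mathscr S$, as one sees by taking $D=\proj_E/2k$.

\begin{lemma}\label{lem:select}
For $F\in\mathscr S$ and $\theta>0$ there is $f:\R^{m\times n}\to\mathcal D$ such that, for all $A,B$,
\[
|f(A)-f(B)|^2\le\|A-B\|/\theta,\qquad F(B)\ge F(A)-\theta-\|A-B\|_{f(A)} .
\]
\end{lemma}

\begin{proof}
Let $\varphi_D(A)=\inf_B\{F(B)+\|A-B\|_D\}$. It is concave and upper semicontinuous in $D$, and its maximum over $\mathcal D$ is $F(A)$. As a function of $A$ it is either identically $-\infty$ or $1$-Lipschitz for $\|\cdot\|$. Let $f(A)$ maximize $\varphi_D(A)-\theta|D|^2$. Then $\varphi_{f(A)}(A)\ge F(A)-\theta$, which is the second claim. By strong concavity, $f(A)$ beats $f(B)$ in the problem at $A$ by at least $\theta|f(A)-f(B)|^2$, and the same holds with $A,B$ exchanged. Adding the two inequalities gives the first claim.
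\end{proof}

We shall use that, if $\Delta=\Pi_E\Delta$, then
\begin{equation}\label{eq:block}
\|\Delta\|_D^2\le2|\Delta|^2\,\|\proj_E^\perp D\proj_E^\perp\| .
\end{equation}

\section{Lower bounds by boundedly many queries}\label{sec:query}

In this section we allow $m+n\le N$, while the entries of $Z$ keep variance $1/N$. The results then apply to the unqueried block of a larger matrix.

\begin{proposition}\label{prop:query}
For every $\eta>0$ there is $k$ with the following property. If $m,n>k$ and $F\in\mathscr S$, there is a search with successive outcomes $\tau_0,\dots,\tau_{k-1}$ such that, for every random matrix $\Xi$ with law $\mu$,
\[
\frac1k\sum_{j<k}\E F(\iota_{\tau_j}Z)\le\E F(\Xi)+\eta\big(1+\KL(\mu|\gamma)\big).
\]
\end{proposition}

\subsection{Functions with no influential direction}
Consider a sequence of dimensions, and of maps $f$ from $\R^{m\times n}$ to positive semidefinite matrices on $\R^{m+n}$. Write $Z^E=\Pi_EZ+\rev_EZ'$. Call the sequence \emph{diffuse} if
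\begin{enumerate}
\item[(a)] $\tr f\le C$ and $|f(A)-f(B)|^2\le C\|A-B\|$, with one constant for the whole sequence;
\item[(b)] $\|\E f(Z)\|\to0$;
\item[(c)] $\E|f(Z)-f(Z^E)|^2\to0$, uniformly over $E$ of order one.
\end{enumerate}

\begin{lemma}\label{lem:diffuse}
Every diffuse sequence satisfies $\E|f(Z)|^2\to0$.
\end{lemma}

\begin{proof}
Since $\E|f|^2\le CN\|\E f\|$, we may assume $N\to\infty$. Let $f=\sum_lf_l$ be the Hermite expansion, and let $Z_s=sZ+\sqrt{1-s^2}Z'$. Then $\E\ip{f(Z)}{f(Z_s)}=\sum_ls^l\E|f_l|^2$. By (a), $\sum_l(1-s^l)\E|f_l|^2\le C\sqrt{1-s}$, so
\begin{equation}\label{eq:tail}
\sum_{l>l_0}\E|f_l|^2\le C/\sqrt{l_0}.
\end{equation}
It therefore suffices to show that $\E|f_l|^2\to0$ for each $l$. For $l=0$ this follows from $|\E f|^2\le C\|\E f\|$. We assume it for all degrees up to $l$ and \emph{all} diffuse sequences, and prove it for degree $l+1$.

\smallskip\noindent(\textbf{Step 1}). We construct two new diffuse sequences. Let $J(A)Z'$ be the degree-one Hermite component of $g_A(Z')\equiv f((A+Z')/\sqrt2)$. Thus $J=J(A)$ is a linear map. Put $\tn J^2=\E'|JZ'|^2=\tr(J^*J)/N$, where $\E'$ integrates over $Z'$ only. The degree-$l$ component $J_l$ of $J(Z)$ satisfies
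\begin{equation}\label{eq:Jl}
\E\tn{J_l}^2=(l+1)2^{-l-1}\E|f_{l+1}|^2 .
\end{equation}
Taking a Hermite component is a contraction in $L^2$. Also, partially resampling some coordinates changes a function less in $L^2$ than resampling them fully. Hence $J$ is bounded in the norm $\tn\cdot$, and it inherits from $f$ the modulus in (a) and property (c). With $|J|=(J^*J)^{1/2}$, define
\[
f^{\rm out}(A)=\E'(JZ')^2,\qquad f^{\rm in}(A)=\E'\big(\widehat{|J|Z'}\big)^2=\frac1N\sum_i\big(\widehat{J^*e_i}\big)^2,
\]
where $(e_i)$ is an orthonormal basis of the target space of $J$. Both maps are quadratic in $J$, so they satisfy (a) and (c).

They also satisfy (b). For a unit vector $e$,
\[
\ip e{\E f^{\rm out}e}\le\E|f(Z)e|^2\le C\|\E f\|\to0 .
\]
The matrix $f^{\rm in}$ is block diagonal. If $e$ is a unit vector in $\R^m$ or $\R^n$, and $E\ni e$ has order one, then
\[
\ip e{\E f^{\rm in}e}\le\E\tn{J\rev_E}^2\le\E|f(Z)-f(Z^E)|^2\to0 .
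\]

\smallskip\noindent(\textbf{Step 2}). Fix $\eta>0$ and $A$. We approximate $J$ within $\eta$, in three stages, with constants independent of $A$ and $N$.

First, let $P$ be the spectral projection of $f^{\rm out}(A)$ onto eigenvalues at least $\theta_1$. Let $\mathcal O(U)=U-P^\perp UP^\perp$. The Gaussian matrix $U=P^\perp(JZ')P^\perp$ satisfies $\|\E'U^2\|\le\theta_1$. By \eqref{eq:wick},
\[
\tn{J-\mathcal OJ}^2=\E'\ip U{g_A(Z')}\le C\,\E'\|U\|\le C\theta_1^{1/4}.
\]
The projection $\mathcal O$ has rank at most $rN$, where $r=C/\theta_1$.

Second, let $E=E_1\oplus E_2$ be the spectral subspace of $f^{\rm in}(A)$ for eigenvalues at least $\theta_2$. Put $\mathcal N=\Pi_EJ^*J\Pi_E$ and $\mathcal C=\min(\mathcal N,1)$, and let
\[
\widetilde Z=(I-\mathcal C)Z'+(2\mathcal C-\mathcal C^2)^{1/2}Z''\sim\gamma .
\]
The difference $Z'-\widetilde Z$ has covariance $2\mathcal C/N$, which is at most the covariance of $\sqrt2\,\Pi_E|J|Z'$. So $\E(\widehat{Z'-\widetilde Z})^2\preceq2\proj_E^\perp f^{\rm in}\proj_E^\perp\preceq2\theta_2I$. By (a) and \eqref{eq:wick},
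\[
2N^{-1}\tr(\mathcal N\mathcal C)=\E|J(Z'-\widetilde Z)|^2\le\E|g_A(Z')-g_A(\widetilde Z)|^2\le C\theta_2^{1/4}.
\]
The quantity $N\tn{\mathcal OJ\Pi_E}^2$ is at most the sum of the $rN$ largest eigenvalues of $\mathcal N$. Splitting these at a level $\theta_3\le1$ gives
\[
\tn{\mathcal OJ\Pi_E}^2\le r\theta_3+C\theta_2^{1/4}/\theta_3 .
\]

Third, the singular directions of $J$ with singular value above $\Lambda$ span a space of dimension at most $CN/\Lambda^2$. Resampling $Z'$ on that space moves it by at most $C/\Lambda$ in expected Frobenius norm. By (a), these directions contribute at most $C/\Lambda$ to $\tn J^2$. The singular values of $\mathcal OJ\rev_E$ are at most those of $J$. Let $\widetilde J$ be $\mathcal OJ\rev_E$ with its singular values capped at $\Lambda$.

Choosing $\theta_1,\theta_3,\theta_2,\Lambda$ in this order, we obtain
\[
\tn{J-\widetilde J}\le\eta,\qquad\widetilde J=\mathcal O\widetilde J\rev_E,\qquad\|\widetilde J\|\le\Lambda .
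\]

\smallskip\noindent(\textbf{Step 3}). Mark with primes the objects attached to a second matrix $A'$. By Cauchy--Schwarz,
\[
|\tr(\widetilde J^*\widetilde J')|\le\Lambda^2\big(\tr(\mathcal O\mathcal O')\tr(\rev_E\rev_{E'})\big)^{1/2}.
\]
Since $\mathcal O\preceq P\otimes I+I\otimes P$ and $P\preceq f^{\rm out}(A)/\theta_1$,
\[
\tr(\mathcal O\mathcal O')\le2N\tr(PP')+2\tr P\tr P'\le C_\eta\big(N\ip{f^{\rm out}(A)}{f^{\rm out}(A')}+1\big).
\]
The same bound holds for $\tr(\rev_E\rev_{E'})$ with $f^{\rm in}$ in place of $f^{\rm out}$. Take $(A,A')=(Z,Z_s)$, and apply the induction hypothesis to $f^{\rm out}$ and $f^{\rm in}$. This gives
\[
s^l\,\E\tn{\widetilde J_l}^2\le N^{-1}\E\tr\big(\widetilde J(Z)^*\widetilde J(Z_s)\big)\le C_\eta s^{l+1}+o(1).
\]
Since $s\in(0,1)$ is arbitrary, $\E\tn{\widetilde J_l}^2\to0$. Since $\eta$ is arbitrary, $\E\tn{J_l}^2\to0$. Now \eqref{eq:Jl} completes the induction.
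\end{proof}

\subsection{Proof of Proposition \ref{prop:query}}
Take $f$ from Lemma \ref{lem:select} with $\theta=\eta/2$. For an outcome $\tau=(E,A)$, let $f_\tau(Z)=\proj_E^\perp f(\iota_\tau Z)\proj_E^\perp$, viewed as a function of the unqueried block. With $\E_Z$ denoting expectation for fixed $\tau$, define the potential
\[
\Theta(\tau)=2\E_Z|f_\tau(Z)|^2-\E_Z\ip{f_\tau(Z)}{f_\tau(Z_{1/2})}=\sum_l(2-2^{-l})\,\E_Z|(f_\tau)_l|^2\in[0,2].
\]

Consider a next query, given by unit vectors $v\in E_1^\perp$ and $u\in E_2^\perp$. Split the Hermite degree as $l'+l''$, where $l'$ counts the coordinates revealed by this query. If the answer is Gaussian, the expected new potential is obtained by compressing $f_\tau$ further and using the weights $2-2^{-l''}$. So the expected decrease of $\Theta$ is at least
\[
\sum_{l'\ge1,\ l''\ge0}2^{-l'-l''}\E_Z|(f_\tau)_{l',l''}|^2+\max_{e\in\{u,v\}}\ip e{\E_Zf_\tau\,e}^2 .
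\]
Suppose that this tends to zero, uniformly over queries, along some sequence. The second term then gives (b), and the first term together with \eqref{eq:tail} gives (c). Hence, by Lemma \ref{lem:diffuse}, for every $\eta_1\in(0,1)$ there is $c=c(\theta,\eta_1)>0$ such that some query has expected decrease greater than $c$ whenever $\E_Z|f_\tau|^2>\eta_1$. Our search makes such a query if one exists, and an arbitrary query otherwise. The query can be taken from a countable dense family, so the search is Borel in the answers and in any parameters on which $F$ depends measurably.

Now run the search on $\Xi$. Let $\mathsf d_j$ be the normalized relative entropy of the next answer given $\tau_j$, with respect to its Gaussian law. Then $\sum_j\E\mathsf d_j\le\KL(\mu|\gamma)$. The new potential is $1/2$-H\"older in the answer, with a constant depending only on $\theta$. By \eqref{eq:T2}, replacing the Gaussian answer by the true one changes its mean by at most $C\mathsf d_j^{1/4}\le c\eta_1+C'\mathsf d_j$. Summing over $j$,
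\[
c\sum_{j<k}\Prob\big(\E_Z|f_{\tau_j}|^2>\eta_1\big)\le2+kc\eta_1+C'\KL(\mu|\gamma).
\]
For large $k$ it follows that $k^{-1}\sum_{j<k}\E|f_{\tau_j}(Z)|^2\le3\eta_1(1+\KL(\mu|\gamma))$.

Fix $j$. By \eqref{eq:chain} and \eqref{eq:T2}, we can couple conditionally on $\tau_j$ so that $\Xi=\iota_{\tau_j}Z+\Delta$, with $\Delta$ in the unqueried block and $\E|\Delta|^2\le2\KL(\mu|\gamma)$. Lemma \ref{lem:select} and \eqref{eq:block} give
\[
\E F(\iota_{\tau_j}Z)-\E F(\Xi)\le\theta+2\KL(\mu|\gamma)^{1/2}\big(\E|f_{\tau_j}(Z)|^2\big)^{1/4}.
\]
Average over $j$ and take $\eta_1$ small. \qed

\section{Proof of Theorem \ref{thm:plant}}\label{sec:plant}

\subsection{Windows and tests}
Suppose that the theorem fails. Then there is a sequence of counterexamples whose $j$-th member has $m\wedge n\ge j$ and admits no suitable $W$ of order at most $j$. Fix a free ultrafilter on the indices. In this section all objects are sequences, and \emph{bounded} means uniformly in $j$. Expectations, and inequalities between them, are understood in the limit along the ultrafilter. In particular, terms of order $1/N$ vanish.

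A \emph{pair} $(x,\Xi)$ consists of a random matrix with $\|\Xi\|\le2$ and a random variable $x$ such that
\[
b(x)\equiv\E\,\KL(\Law(\Xi|x)|\gamma)<\infty .
\]
Adjoining to $x$ a variable with $e^{O(N)}$ values gives another pair.

A \emph{window} $\sigma=(x,z,E_\sigma,A_\sigma)$ consists of such a variable $z$, coupled in any way with $(x,\Xi)$, and the outcome of a search on $\Xi$ of bounded length. The search may depend on $(x,z)$. Put $\Xi^\sigma=\iota_\sigma Z$. A window $\sigma'$ \emph{extends} $\sigma$ if $z$ is a function of $z'$ and $E_\sigma\subset E_{\sigma'}$. It \emph{continues} $\sigma$ if $z'=z$ and the search is prolonged. Any two windows have a common extension.

Call $\sigma$ \emph{$\delta$-closed} if every continuation $\sigma'$ satisfies
\begin{equation}\label{eq:closed}
\E\,\KL\big(\Law(\Xi^{\sigma'}|\sigma)\,\big|\,\gamma_\sigma\big)\le\delta .
\end{equation}
By \eqref{eq:chain}, the left side is the increment from $\sigma$ to $\sigma'$ of $\E\KL(\Law(\Xi^\sigma|x,z)|\gamma)$, a quantity bounded by $b(x,z)$. By nearly maximizing this quantity, we see that every window has a $\delta$-closed continuation. Moreover, continuations of $\delta$-closed windows are $\delta$-closed.

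Let $c$ be a function of a window. A \emph{test over $c$} is a measurable family $U_c\in\Lambda\mathscr S$, with $\Lambda$ bounded, such that $\int e^{NU_c}d\gamma\le2$. Set
\[
\vis(c)\equiv\sup\{\E U_c(\Xi):U\text{ is a test over }c\}\in[0,b(c)] .
\]
Soft maxima of tests are tests. In particular, adjoining to $c$ a label with boundedly many values does not change $\vis(c)$.

\subsection{Likelihoods as tests}
Let $\omega=(E_\omega,A_\omega)$ have bounded order, with $A_\omega=\rev_{E_\omega}A_\omega$ of bounded operator norm. For $\kappa\in(0,1)$ define
\[
L_\omega=\frac{d\,\OU_\kappa\gamma_\omega}{d\gamma},\qquad\lambda_\omega=\frac1N\log\OU_\kappa\big(L_\omega\vee e^{-N}\big).
\]
The function $N^{-1}\log L_\omega$ is a strongly concave quadratic in $\rev_{E_\omega}B$ with bounded coefficients. Hence $\lambda_\omega$ is a bounded function of $\rev_{E_\omega}B$ with bounded Lipschitz constant. By reversibility,
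\begin{equation}\label{eq:lambda}
e^{N\lambda_\omega}\gamma\le\OU_{\kappa^2}\gamma_\omega+e^{-N}\gamma .
\end{equation}

\begin{lemma}\label{lem:lik}
Let $\sigma$ be $\delta$-closed and let $c$ be a function of $\sigma$. Let $\omega$ be drawn given $\sigma$ in such a way that
\begin{equation}\label{eq:hyp}
\E\,\KL\big(\OU_{\sqrt\kappa}\,\E[\gamma_\omega|\sigma]\,\big|\,\OU_{\sqrt\kappa}\gamma_\sigma\big)\le\delta .
\end{equation}
Then $\Lambda_c(B)\equiv N^{-1}\log\E[e^{N\lambda_\omega(B)}|c]$ is a test, and some continuation $\sigma'$ of $\sigma$ satisfies
\[
\E\,\KL\big(\OU_\kappa\Law(\Xi^{\sigma'}|c)\,\big|\,\gamma\big)\le\E\Lambda_c(\Xi)+\frac{9\delta}{1-\kappa}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:lambda}, $\Lambda_c$ is a test. Apply Proposition \ref{prop:query} conditionally on $\sigma$, to a multiple of $\Lambda_c\circ\iota_\sigma$ on the unqueried block. The conditional relative entropies have mean at most $b(x,z)$. So some continuation $\sigma'$ satisfies $\E\Lambda_c(\Xi^{\sigma'})\le\E\Lambda_c(\Xi)+\delta$.

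By \eqref{eq:closed}, \eqref{eq:hyp} and \eqref{eq:T2}, the measures $\OU_{\sqrt\kappa}\Law(\Xi^{\sigma'}|\sigma)$ and $\OU_{\sqrt\kappa}\E[\gamma_\omega|\sigma]$ are each within mean squared Wasserstein distance $2\delta$ of $\OU_{\sqrt\kappa}\gamma_\sigma$. Put $\mu_c=\OU_\kappa\Law(\Xi^{\sigma'}|c)$ and $\nu_c=\OU_\kappa\E[\gamma_\omega|c]$. Smoothing once more, \eqref{eq:smooth} and convexity give $\E\KL(\mu_c|\nu_c)\le8\delta/(1-\kappa)$. Finally,
\[
\KL(\mu_c|\gamma)=\KL(\mu_c|\nu_c)+\frac1N\int\log\E[L_\omega|c]\,d\mu_c .
\]
By Jensen's inequality for the kernel $\OU_\kappa$, the last term has mean at most $\E\Lambda_c(\Xi^{\sigma'})$.
\end{proof}

Taking $\omega=(E_\sigma,A_\sigma)$, we find that every $\delta$-closed window has a continuation with
\begin{equation}\label{eq:quiet}
\E\,\KL\big(\OU_\kappa\Law(\Xi^{\sigma'}|c)\,\big|\,\gamma\big)\le\vis(c)+\frac{9\delta}{1-\kappa}.
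\end{equation}
Note that $\|A_\sigma\|\le4$ for every window. So smoothing moves $\Xi^\sigma$ by at most $C\sqrt{1-\kappa}$ in expected operator norm, with $C$ universal.

\begin{lemma}\label{lem:persist}
For every test $U_x$ and every $\eps>0$ there are $\sigma_0$ and $\delta$ such that $\E U_x(\Xi^\sigma)\ge\E U_x(\Xi)-\eps$ for all $\delta$-closed extensions $\sigma$ of $\sigma_0$.
\end{lemma}

\begin{proof}
We use only that $U_x\in\Lambda\mathscr S$, so we may take $\Lambda=1$. Let $D=f(\Xi)$, with $f$ given by Lemma \ref{lem:select} for $U_x$ and $\theta=\eps/2$. Let $s_1\ge s_2\ge\cdots$ be the eigenvalues of $D$. Since $\sum_r\E s_r\le1$ and $\sum_r1/(r\log r)=\infty$, for any $\eta>0$ there are arbitrarily large fixed $r$ with $\E s_{r+1}\le\eta/(r\log r)$.

Let $z_0$ list the top $r$ eigenvectors of $D$, rounded to a $(1/r)$-net of the sphere. Let $\sigma_0$ query a subspace $E_0$ that depends only on $z_0$ and contains the rounded vectors. With $c=(x,z_0)$,
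\[
b(c)\le b(x)+r\log(3r),\qquad\E\|\proj_{E_0}^\perp D\proj_{E_0}^\perp\|\le\frac\eta{r\log r}+\frac1{r^2}.
\]
Take $\kappa$ close to one and $\delta\le(1-\kappa)/9$. For a $\delta$-closed extension $\sigma$, take $\sigma'$ from \eqref{eq:quiet}. Let $\Xi_1$ and $\Xi_2$ be the smoothings of $\Xi$ and $\Xi^{\sigma'}$.

Given $c$, the matrices $\rev_{E_0}\Xi_1$ and $\rev_{E_0}\Xi_2$ have the same law. Both $\Xi_1$ and $\Xi_2$ have mean conditional relative entropy at most $b(c)+1$. By the chain rule and \eqref{eq:T2}, they can be coupled so that $\Delta=\Xi_1-\Xi_2$ satisfies $\Delta=\Pi_{E_0}\Delta$ and $\E|\Delta|^2\le8(b(c)+1)$. By Lemma \ref{lem:select} and \eqref{eq:block},
\[
\E U_x(\Xi)-\E U_x(\Xi_2)\le\frac\eps2+C\sqrt{1-\kappa}+4\Big[\big(b(x)+1+r\log 3r\big)\Big(\frac\eta{r\log r}+\frac1{r^2}\Big)\Big]^{1/2}.
\]
By \eqref{eq:closed} and \eqref{eq:T2}, $\E U_x(\Xi_2)\le\E U_x(\Xi^\sigma)+C\sqrt{1-\kappa}+\sqrt{2\delta}$. Choose $\eta$ and $1-\kappa$ small and $r$ large.
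\end{proof}

\subsection{Nested values are determined by windows}
Consider bounded families $\Psi_x$ whose Lipschitz constants for $\|\cdot\|$ are bounded. Call such a family \emph{determined} for the pair $(x,\Xi)$ if for every $\eps>0$ there are $\sigma_0$ and $\delta$ with
\[
\E|\Psi_x(\Xi^\sigma)-\Psi_x(\Xi)|\le\eps\quad\text{for all $\delta$-closed extensions $\sigma$ of $\sigma_0$.}
\]
Linear combinations of determined families are determined. A function of $\rev_{E_x}B$, with $E_x$ of bounded order, is determined: query $E_x$.

\begin{lemma}\label{lem:dv}
If $\Psi_x$ is determined, then $\E\Psi_x(\Xi)\le\vis(x)+\E N^{-1}\log\int e^{N\Psi_x}d\gamma$.
\end{lemma}

\begin{proof}
Take $\kappa$ close to one, then $\delta\ll1-\kappa$, and then $\sigma'$ as in \eqref{eq:quiet} with $c=x$, extending $\sigma_0$. The mean of $\Psi_x$ at the smoothing of $\Xi^{\sigma'}$ is arbitrarily close to $\E\Psi_x(\Xi)$. Bound it by the Gibbs variational principle and \eqref{eq:quiet}.
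\end{proof}

\begin{proposition}\label{prop:det}
Let $\Phi_x\in\mathscr G_\ell(d)$ be built from members of $\mathscr G_0(d)$ that are bounded by a constant $c_0$. Then $\Phi_x$ is determined for every pair $(x,\Xi)$.
\end{proposition}

\begin{proof}
The case $\ell=0$ was noted above. Assume the claim at depth $\ell-1$ for all pairs. After a change of sign, which may depend on $x$, we have $\Phi_x=\max_y\Phi_{xy}$. Fix a small $\eps>0$. Constants $C$ in this proof are universal.

\smallskip\noindent(\textbf{Step 1}). Let $y$ attain the maximum at $\Xi$, and apply the induction hypothesis to $((x,y),\Xi)$. This gives $\sigma_0$ and $\delta$ such that
\begin{equation}\label{eq:easy}
\E\big(\Phi_x(\Xi)-\Phi_x(\Xi^\sigma)\big)_+\le\eps
\end{equation}
for all $\delta$-closed extensions $\sigma$ of $\sigma_0$.

Choose a test $U_x\in\Lambda\mathscr S$ with $\E U_x(\Xi)\ge\vis(x)-\eps^2$. Choose $\kappa$ with $(1+\Lambda)\sqrt{1-\kappa}\le\eps^2$. Enlarge $\sigma_0$ and decrease $\delta$ so that $\delta\le\eps^2(1-\kappa)$ and Lemma \ref{lem:persist} holds with accuracy $\eps^2$. Fix a $\delta$-closed extension $\sigma$. In view of \eqref{eq:easy}, it suffices to prove
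\begin{equation}\label{eq:hard}
\E\Phi_x(\Xi^\sigma)\le\E\Phi_x(\Xi)+C\eps .
\end{equation}

\smallskip\noindent(\textbf{Step 2}). We plant a good move for the resampled matrix. Let $Z^\circ$ be independent of $\sigma$, with law $\gamma$ conditioned on $\|Z^\circ\|\le2$. Now let $y$ attain the maximum at $\iota_\sigma Z^\circ$. Apply the induction hypothesis to the pair $((\sigma,y),Z^\circ)$ and the family $\Phi_{xy}\circ\iota_\sigma$. Apply also \eqref{eq:quiet} to this pair, with $c=\sigma$ and $\sqrt\kappa$ in place of $\kappa$. For this pair $\vis(\sigma)\le b(\sigma)=0$. Hence, for any $\eta>0$, there is a window $\sigma_1$ on $Z^\circ$ with $E_{\sigma_1}\supset E_\sigma$ and
\[
\E\,\KL\big(\OU_{\sqrt\kappa}\Law(\iota_{\sigma_1}Z|\sigma)\,\big|\,\gamma\big)\le\eta,\qquad
\E\Phi_{xy}(\iota_\sigma\iota_{\sigma_1}Z)\ge\E\Phi_x(\Xi^\sigma)-\eps .
\]
Let $\omega$ consist of $y$, $E_\omega=E_{\sigma_1}$ and $A_\omega=\iota_\sigma(A_{\sigma_1})$. Then $\iota_\omega=\iota_\sigma\iota_{\sigma_1}$ and $\|A_\omega\|\le8$. By data processing, \eqref{eq:hyp} holds with $\eta$ in place of $\delta$.

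Put $a_\omega=\int\Phi_{xy}\,d\gamma_\omega$. Let $a=a(\sigma)$ be the largest multiple of $\eps$ not exceeding $\E[a_\omega|\sigma]-\eps$. Then
\[
\E a\ge\E\Phi_x(\Xi^\sigma)-3\eps,\qquad\Prob(a_\omega\ge a\mid\sigma)\ge p_0\equiv\eps/(2c_0+2\eps).
\]
Replace the law of $\omega$ given $\sigma$ by its conditioning on $\{a_\omega\ge a\}$. For a mixture $\nu=p\nu_1+(1-p)\nu_2$ one has $p\KL(\nu_1|\cdot)\le\KL(\nu|\cdot)+N^{-1}\log2$. So, with $\eta=p_0\delta$, condition \eqref{eq:hyp} holds for the new law.

Put $c=(x,a)$, so that $\vis(c)=\vis(x)$. Take $\Lambda_c$ and $\sigma'$ from Lemma \ref{lem:lik}. Bound the relative entropy there from below with the test $U_x$, and then use Lemma \ref{lem:persist}:
\begin{equation}\label{eq:low}
\E\Lambda_c(\Xi)\ge\E U_x(\Xi^{\sigma'})-C\eps^2\ge\vis(x)-C\eps^2 .
\end{equation}

\smallskip\noindent(\textbf{Step 3}). We transfer the move to $\Xi$. Define
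\[
\Psi_{c,\omega}=\lambda_\omega+\eps\,(a-\Phi_{xy}),\qquad\bar\Psi_c(B)=N^{-1}\log\E\big[e^{N\Psi_{c,\omega}(B)}\,\big|\,c\big].
\]
Since $\Phi_{xy}\le\Phi_x$,
\begin{equation}\label{eq:point}
\bar\Psi_c\ge\Lambda_c+\eps\,(a-\Phi_x).
\end{equation}
Under $\OU_{\kappa^2}\gamma_\omega$, the mean of $\Phi_{xy}$ is at least $a-C\eps^2$. By \eqref{eq:lambda} and \eqref{eq:T2}, if $\eps(2c_0+2\eps)\le1$, then
\[
N^{-1}\log\int e^{N\Psi_{c,\omega}}d\gamma\le C\eps^2 .
\]

Given $(c,\Xi)$, draw $\omega^*$ from $\Law(\omega|c)$ tilted by $e^{N\Psi_{c,\omega}(\Xi)}$. Let $\mathcal I$ be the mean normalized relative entropy of the tilted law with respect to $\Law(\omega|c)$. It is bounded because $\Psi$ is bounded, so $((c,\omega^*),\Xi)$ is a pair. The family $\Psi_{c,\omega^*}$ is determined for this pair, because $\lambda_\omega$ is a function of $\rev_{E_\omega}B$ and $\Phi_{xy}$ has depth $\ell-1$. Lemma \ref{lem:dv} therefore gives a test $U'$ over $(c,\omega^*)$ with
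\[
\E\Psi_{c,\omega^*}(\Xi)\le\E U'_{c,\omega^*}(\Xi)+C\eps^2 .
\]
Let $\bar U_c$ be the soft maximum of $U'_{c,\omega}$ under $\Law(\omega|c)$. It is a test over $c$. Two applications of the Gibbs variational principle give
\[
\E\bar\Psi_c(\Xi)=\E\Psi_{c,\omega^*}(\Xi)-\mathcal I\le\E\bar U_c(\Xi)+C\eps^2\le\vis(x)+C\eps^2 .
\]
Combining this with \eqref{eq:low} and \eqref{eq:point} gives $\eps\,\E(a-\Phi_x(\Xi))\le C\eps^2$. This proves \eqref{eq:hard}.
\end{proof}

\subsection{Completion of Theorem \ref{thm:plant}}
In the sequence of counterexamples, subtract $\Phi_x(0)$ from the depth-zero functions that make up $\Phi_x$, and truncate them to $[-10,10]$. Truncation commutes with maxima and minima. So, up to the subtracted constant, $\Phi_x$ is unchanged on $\{\|B\|\le10\}$. The complement of this set contributes nothing in the limit.

Take $\sigma_0$ and $\delta$ from Proposition \ref{prop:det} with accuracy $\eps/2$, and decrease $\delta$ so that $9\delta/(1-\kappa)\le\eps/2$. If $\ell=0$, let $\sigma_0$ also query the columns of $u$ and $w$. Apply \eqref{eq:quiet} to a $\delta$-closed continuation of $\sigma_0$, with $c$ constant. Here $\vis(c)\le\KL(\Law(\Xi)|\gamma)=0$. The configuration of $\sigma'$ has bounded order and satisfies both conclusions for all $j$ in a member of the ultrafilter. This is a contradiction. \qed

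\section{Proof of Theorem \ref{thm:RS}}\label{sec:RS}

In this section constants may depend on $k$ and $\kappa$.

\subsection{An enriched model}
Put $\kappa'=(1+\kappa)/2$. Let $\mathcal Z$ be the convex set of $z=(t,q,p)$ with
\[
t\ge0,\quad0\preceq q,p\preceq2MI,\quad tI+q_{11}\preceq\kappa'I,\quad tI+p_{22}\preceq\kappa'I .
\]
Order triples componentwise, and put $e=(1,I,I)$. Let $\xi=(\zeta,\zeta')\in\R^{m\times k}\times\R^{n\times k}$ be standard Gaussian, and set
\[
\alpha_\xi=\big[Y+\mathrm i\zeta/\sqrt N,\ V\big],\qquad\beta_\xi=\big[X,\ H+\mathrm i\proj_X^\perp\zeta'/\sqrt N\big],\qquad A_\xi=\alpha_\xi\beta_\xi^\top .
\]
Note that $A_\xi$ is affine in $\xi$. With $\ip\cdot\cdot$ extended bilinearly, define
\begin{multline*}
L_W(z,y)=\E_\xi\exp\Big\{\sqrt N\big(\ip{A_\xi}{y_0}+\ip{\alpha_\xi}{y_1}+\ip{\beta_\xi}{y_2}\big)\\
-\frac N2\big(t\ip{A_\xi}{A_\xi}+\ip{\alpha_\xi q}{\alpha_\xi}+\ip{\beta_\xi p}{\beta_\xi}\big)\Big\}.
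\end{multline*}
Under the \emph{reference law}, $y=(\sqrt t\,g_0,\,g_1q^{1/2},\,g_2p^{1/2})$ with $g=(g_0,g_1,g_2)$ standard Gaussian. Put
\begin{align*}
\mu&=\sqrt N\big(\sqrt t\,A_W,\ \alpha q^{1/2},\ \beta p^{1/2}\big),\\
\mathcal L\xi&=\big(\sqrt t\,(\zeta X^\top+V\zeta'^\top\proj_X^\perp),\ [\zeta,0]q^{1/2},\ [0,\proj_X^\perp\zeta']p^{1/2}\big).
\end{align*}
The operator $\mathcal K=\mathcal L^*\mathcal L$ sends $(\zeta,\zeta')$ to $(\zeta(tI+q_{11}),\proj_X^\perp\zeta'(tI+p_{22}))$, so $\|\mathcal K\|\le\kappa'<1$. The integral defining $L_W$ thus converges absolutely, also jointly in $(\xi,g)$, and
\begin{equation}\label{eq:explicit}
\log L_W=\ip\mu g-\frac{|\mu|^2}2-\frac12\big|(I-\mathcal K)^{-1/2}\mathcal L^*(g-\mu)\big|^2-\frac12\log\det(I-\mathcal K).
\end{equation}
So $L_W$ is the density of $\mathcal N(\mu,I-\mathcal L\mathcal L^*)$ with respect to the standard Gaussian measure. From now on $W\sim\rho$, and $g$ has this law given $W$. Put $L=\int L_{W'}\rho(dW')$ and
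\[
f_W(z)=N^{-1}\E[\log L\mid W],\qquad f(z)=\E f_W(z).
\]
At $z=(\kappa,0,0)$ the matrix $g_0/\sqrt N$ has law $\nu_\rho$. Hence $f(\kappa,0,0)=\KL(\nu_\rho|\gamma)$.

Write $g=\mu+(I-\mathcal L\mathcal L^*)^{1/2}g^\circ$ with $g^\circ$ standard, and let $\|g^\circ\|$ be the largest operator norm of its three blocks. For every configuration, $|\mathcal L^*g^\circ|\le C\|g^\circ\|$ and $|\ip\mu{g^\circ}|\le C\sqrt N\|g^\circ\|$. By \eqref{eq:explicit}, each $\log L_{W'}$, and hence $\log L$, has the following bounds. Its size, and its Lipschitz constant in $(\sqrt t,q^{1/2},p^{1/2})$, are at most $C(N+\|g^\circ\|^2)$. Its gradient in $g^\circ$ is at most $C(\sqrt N+\|g^\circ\|)$. With the Gaussian Poincar\'e inequality, we get, uniformly in $W$ and $\rho$,
\begin{equation}\label{eq:reg}
|f_W|\le C,\qquad|f_W(z)-f_W(z')|\le C|z-z'|^{1/2},\qquad\mathrm{Var}(\log L\mid W)\le CN .
\end{equation}
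The same bounds hold for the channel \eqref{eq:channel} and $\psi_W$. Indeed, that channel is the present one at $t=0$, with $\proj_X^\perp$ deleted from $\mathcal L$.

\subsection{An approximate Hamilton--Jacobi equation}
Let $\mathsf c,\mathsf a,\mathsf b$ be $N^{-1/2}$ times the gradients of $\log L$ in $y_0,y_1,y_2$. Define $\mathsf c_W,\mathsf a_W,\mathsf b_W$ in the same way from $\log L_W$. Then $\mathsf c,\mathsf a,\mathsf b$ are the posterior means of $\mathsf c_W,\mathsf a_W,\mathsf b_W$. The latter are obtained from $A_\xi,\alpha_\xi,\beta_\xi$ by substituting $-(I-\mathcal K)^{-1}\mathcal L^*(g-\mu)$ for $\mathrm i\xi$. In particular, $\mathsf c_W=\mathsf a_W\mathsf b_W^\top$.

At the true $W$, the substituted vector is centered Gaussian with covariance $\mathcal K(I-\mathcal K)^{-1}$. By Jensen's inequality, all fixed moments of $|\mathsf a|,|\mathsf b|,|\mathsf c|$ are therefore bounded. Moreover, since $5+\kappa'/(1-\kappa')\le M$, the matrices $R_a=\E\,\mathsf a^\top\mathsf a$ and $R_b=\E\,\mathsf b^\top\mathsf b$ satisfy
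\begin{equation}\label{eq:moves}
0\preceq R_a,R_b\preceq MI,\qquad(R_a)_{22}\preceq I,\qquad(R_b)_{11}\preceq I .
\end{equation}

Along an increasing segment in $\mathcal Z$, realize $y$ under the reference law as a Brownian motion. The exponential in the definition of $L_W$ is a martingale for each $\xi$, so $L$ and $\nabla_yL$ are martingales. After tilting by $L$, the processes $\mathsf a,\mathsf b,\mathsf c$ are martingales. It\^o's formula gives
\begin{equation}\label{eq:ito}
N^{-1}d\log L=\tfrac12\big(|\mathsf c|^2dt+\tr(\mathsf a^\top\mathsf a\,dq)+\tr(\mathsf b^\top\mathsf b\,dp)\big)+d\mathcal M ,
\end{equation}
where $\mathcal M$ is a martingale of variance at most $C/N$. Consequently,
\[
\partial_tf=\tfrac12\E|\mathsf c|^2,\qquad\nabla_qf=\tfrac12R_a,\qquad\nabla_pf=\tfrac12R_b ,
\]
and \emph{all three are bounded and increasing in $z$}. Put
\[
\osc_\delta(z)=\partial_ef(z+\delta e)-\partial_ef(z),\qquad\varsigma=\sup_{z\in\mathcal Z}\E|N^{-1}\log L-f(z)| .
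\]
By orthogonality of martingale increments, each of $\mathsf a,\mathsf b,\mathsf c$ changes by at most $2\osc_\delta(z)$ in mean square between $z$ and any $z'$ with $z\preceq z'\preceq z+\delta e$.

\begin{lemma}\label{lem:HJ}
If $\delta\le1$ and $z,z+\delta e$ are interior points of $\mathcal Z$, then at $z$,
\[
\big|\partial_tf-\tfrac12\tr(R_aR_b)\big|\le C\Big(\osc_\delta(z)^{1/2}+\frac{\varsigma+N^{-1/4}}\delta\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Along $z+s(0,I,0)$, the quadratic variation of $\mathsf a$ gives
\[
\frac d{ds}\E|\mathsf a|^2=N^{-1}\E|\nabla^2_{y_1}\log L|^2 .
\]
So $\E|\nabla_{y_1}^2\log L|^2\le CN/\delta$ for some $s\in[0,\delta]$. This Hessian equals $N\Cov(\mathsf a_W)$, where $\Cov$ is the posterior covariance, plus the posterior mean of $\nabla^2_{y_1}\log L_W$. The last matrix has bounded operator norm and size $2km$. Hence $\E\|\Cov(\mathsf a_W)\|^2\le C/(N\delta)$ at this $s$. Cauchy--Schwarz, applied column by column, gives
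\[
|\mathsf c-\mathsf a\mathsf b^\top|^2\le C\|\Cov(\mathsf a_W)\|\tr\Cov(\mathsf b_W).
\]
Returning to the point $z$, we obtain
\begin{equation}\label{eq:fact}
\E|\mathsf c-\mathsf a\mathsf b^\top|\le C\big(\osc_\delta(z)^{1/2}+(N\delta)^{-1/4}\big).
\end{equation}

Next integrate \eqref{eq:ito} from $z$ to $z+\delta(0,Q,0)$, where $0\preceq Q\preceq I$. The left side is within $2\varsigma$ of a constant in $L^1$. The drift is within $C\delta\osc_\delta(z)^{1/2}$ in $L^1$ of $\frac\delta2\tr(Q\,\mathsf a^\top\mathsf a)$, evaluated at $z$. Letting $Q$ run over a finite spanning family gives
\begin{equation}\label{eq:conc}
\E|\mathsf a^\top\mathsf a-R_a|\le C\big(\osc_\delta(z)^{1/2}+(\varsigma+N^{-1/2})/\delta\big).
\end{equation}
Since $|\mathsf a\mathsf b^\top|^2=\tr(\mathsf a^\top\mathsf a\,\mathsf b^\top\mathsf b)$, the claim follows from \eqref{eq:fact}, \eqref{eq:conc}, Cauchy--Schwarz and the moment bounds.
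\end{proof}

\subsection{Solving the equation}

\begin{proposition}\label{prop:game}
For every $\eps>0$ there are $\varsigma_0>0$, $T_0$ and $N_0$ such that $|\Gamma(f(0,\cdot,\cdot))-f(\kappa,0,0)|\le\eps$ whenever $\varsigma\le\varsigma_0$, $T\ge T_0$ and $N\ge N_0$.
\end{proposition}

\begin{proof}
View \eqref{eq:Gamma} as a game whose state starts at $(\kappa,0,0)$. In round $j$ the state moves by $(\kappa/T)(-1,q_j,p_j)$, and the cost $(\kappa/2T)\tr(q_jp_j)$ is paid. Every state $z$ satisfies $tI+q_{11}\preceq\kappa I$ and $tI+p_{22}\preceq\kappa I$. For a gradient of the form $(\tau,R_a/2,R_b/2)$, the first-order gain of a move $(q,p)$, net of the cost, is $\kappa/T$ times
\begin{equation}\label{eq:gain}
\tfrac12\tr(R_aR_b)-\tau-\tfrac12\tr\big((q-R_b)(p-R_a)\big).
\end{equation}
By \eqref{eq:moves}, either player can legally make the last term vanish.

We choose small $r\le(1-\kappa)/20$, then $\lambda\ll r$, then $\delta\ll\lambda$. After that we choose $T_0,N_0$ large and $\varsigma_0$ small. All points used below are then interior to $\mathcal Z$.

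\smallskip\noindent(\textbf{Lower bound}). Define
\[
f^+(z)=\max_{z'\in\mathcal Z}\Big\{f(z')-\frac{|z'-z-re|^2}{2\lambda}\Big\}.
\]
Since $f$ is Lipschitz, $|f^+-f|\le Cr$ at the states of the game, and a maximizer $z'$ is within $C\lambda$ of $z+re$. Maximality gives, for $z'+w\in\mathcal Z$ and for every $w$ respectively,
\[
f(z'+w)\le f(z')+\ip{\nabla f(z')}w+\frac{|w|^2}{2\lambda},\qquad
f^+(z+w)\ge f^+(z)+\ip{\nabla f(z')}w-\frac{|w|^2}{2\lambda}.
\]
Take $w=2\delta e$ in the first inequality. Since $f$ is convex along $e$, this gives $\osc_\delta(z')\le C\delta/\lambda$. By Lemma \ref{lem:HJ}, the first two terms of \eqref{eq:gain} cancel at $z'$, up to an error as small as we wish.

Let the maximizing player choose $q=R_b(z')$. By the second inequality, $f^+$ minus the accumulated cost then drops in each round by at most $\eps/(2T)+C/(\lambda T^2)$, whatever the reply. Summing over the rounds gives $\Gamma(f(0,\cdot,\cdot))\ge f(\kappa,0,0)-\eps$.

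\smallskip\noindent(\textbf{Upper bound}). Let a bar denote the average over the points $z+se+w$, with $s$ uniform on $[r,2r]$ and $w$ uniform in the ball of radius $\lambda$. Then $|\bar f-f|\le Cr$, and $\nabla\bar f$ is Lipschitz with constant $C/\lambda$. Telescoping in $s$ gives $\overline{\osc_\delta}\le C\delta/r$. By Lemma \ref{lem:HJ} and Jensen's inequality, $\partial_t\bar f$ is as close as we wish to $\frac12\overline{\tr(R_aR_b)}$.

By monotonicity, the value of $R_a$ at $z+se+w$ lies between its values at $z+(s\pm\lambda)e$, and the same holds for $R_b$. So replacing $w$ by $0$ changes the averages of $R_a$, $R_b$ and $\tr(R_aR_b)$ by at most $C\lambda/r$. On the line $w=0$, both matrices increase with $s$, so
\[
\tr\big((R_a(s)-R_a(s'))(R_b(s)-R_b(s'))\big)\ge0 .
\]
Averaging over $s$ and $s'$ gives $\overline{\tr(R_aR_b)}\ge\tr(\bar R_a\bar R_b)-C\lambda/r$.

Let the minimizing player choose $p=\bar R_a$. By \eqref{eq:gain}, $\bar f$ minus the accumulated cost then rises in each round by at most $\eps/(2T)+C/(\lambda T^2)$. Summing gives $\Gamma(f(0,\cdot,\cdot))\le f(\kappa,0,0)+\eps$.
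\end{proof}

\subsection{Completion of Theorem \ref{thm:RS}}
For a general prior $\varsigma$ need not be small, so we decompose $\rho$. Fix $\eta>0$. By \eqref{eq:reg}, the configurations can be partitioned into at most $C_\eta$ classes such that, within each class, the functions $f_W$ differ by at most $\eta$ in supremum norm, and so do the functions $\psi_W$. Classes of mass less than $1/N$ contribute at most $C_\eta/N$ to either side of the theorem.

Let $\mathcal C$ be one of the other classes. Define $L^{\mathcal C}$ and $f^{\mathcal C}$ with the prior $\rho(\cdot|\mathcal C)$. Let $\psi^{\mathcal C}$ be the normalized relative entropy of the channel \eqref{eq:channel} with this prior. We have $\log L-\log L^{\mathcal C}\ge-\log N$ pointwise. Given $W\in\mathcal C$, this difference has non-positive mean, because relative entropy is non-negative. So its conditional $L^1$ norm is at most $2\log N$. The same argument applies to \eqref{eq:channel}. Together with \eqref{eq:reg}, this gives, for all $W\in\mathcal C$,
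\[
\|f_W-f^{\mathcal C}\|_\infty+\|\psi_W-\psi^{\mathcal C}\|_\infty+\varsigma^{\mathcal C}\le C\eta+CN^{-1/2}.
\]

The channel \eqref{eq:channel} and the enriched model at $t=0$ differ only in the noise on the $2k^2$ coordinates $X^\top g_2$. So their outputs can be coupled at bounded mean squared distance. Both log-densities have gradient at most $C(\sqrt N+|g_1|+|g_2|)$. Use each log-density as a test function in the variational formula for the relative entropy of the other model. This gives
\[
\|\psi^{\mathcal C}-f^{\mathcal C}(0,\cdot,\cdot)\|_\infty\le CN^{-1/2}.
\]

The functional $\Gamma$ is $1$-Lipschitz in the supremum norm. For small $\eta$ and large $T,N$, Proposition \ref{prop:game} applied to $\rho(\cdot|\mathcal C)$ shows that $|\Gamma(\psi_W)-f_W(\kappa,0,0)|\le\eps/2$ on $\mathcal C$. Averaging over $W$ finishes the proof. \qed

\section{Proofs of Theorems \ref{thm:one} and \ref{thm:nested}, and proofs for Section \ref{sec:app}}\label{sec:final}

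Recall that $\kappa=1-\eps^2$. Theorem \ref{thm:RS} with accuracy $\eps^2$ gives, for all $\rho$ of order at most $k$,
\begin{equation}\label{eq:pen}
\big|\pen(\rho)-\sqrt{2\KL(\nu_\rho|\gamma)}\big|\le\sqrt2\,\eps .
\end{equation}

\subsection{Proof of Theorem \ref{thm:nested}}
Let $\Phi=\max_x\Phi_x$. We claim that
\begin{equation}\label{eq:step}
\Big|\E\Phi(Z)-\sup_\rho\big\{\E\Phi_x(\iota_WZ)-\pen(\rho)\big\}\Big|\le C\eps .
\end{equation}
For any $\rho$, smoothing moves $\iota_WZ$ by at most $C\eps$ in expected operator norm. By \eqref{eq:T2} and \eqref{eq:pen},
\[
\E\Phi_x(\iota_WZ)\le\int\Phi\,d\nu_\rho+C\eps\le\E\Phi(Z)+\pen(\rho)+C\eps .
\]

Conversely, let $x$ attain the maximum at the conditioned matrix $\Xi$. Concentration gives $\E\Phi(\Xi)=\E\Phi(Z)+o(1)$. Theorem \ref{thm:plant} with accuracy $\eps^2$ gives a law $\rho$ with
\[
\E\Phi_x(\iota_WZ)\ge\E\Phi(\Xi)-\eps^2,\qquad\KL(\nu_\rho|\gamma)\le\eps^2 .
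\]
For fixed $m,n$, the configurations form a compact set, and both left sides are weakly continuous in $\rho$. So we may replace $\rho$ by an empirical measure drawn from it, at an arbitrarily small cost. Then $\pen(\rho)\le C\eps$ by \eqref{eq:pen}, which proves \eqref{eq:step}.

The case of a minimum follows by changing signs. Since $\Phi_x\circ\iota_W\in\mathscr G_{\ell-1}(d)$, induction on $\ell$ in \eqref{eq:rec} completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:one}}
Put $\Phi_x(B)=F_x(Bu,B^\top w)$. If $\proj_X^\perp u=0$ and $\proj_V^\perp w=0$, then $\Phi_x(\iota_WZ)=F_x(A_Wu,A_W^\top w)$. So it suffices to prove \eqref{eq:step} under these constraints. The first half of its proof applies to any index set.

For the second half, partition the unit ball containing $S$ into cells of diameter at most $\eps$. Take an $\eps$-net of the ball of radius $2$ in $\R^{m\times d}\times\R^{n\times d}$. For each cell that meets $S$ and each net point $y$, choose a point of $S$ in that cell which maximizes $F_x(y)$ over the cell up to $\eps$. The chosen points form a set $S'$ with at most $e^{bN}$ elements, where $b=b(d,\eps)$. By the Lipschitz property,
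\[
\sup_{x\in S}\Phi_x(B)\le\max_{x\in S'}\Phi_x(B)+C\eps\qquad\text{for }\|B\|\le2 .
\]
Now argue as before, using Theorem \ref{thm:plant} with $\ell=0$. Its last sentence supplies the constraints on $X$ and $V$. \qed

\subsection{Proofs of the corollaries}
For Corollary \ref{cor:kin}, apply Theorem \ref{thm:one} with $w=0$ and $F_u(y)=-\dist(y,L)$, and use Gaussian concentration. For Corollary \ref{cor:gordon}, take $w=0$ and $F_u(y)=-\sup_{v\in S_2}\{\ip vy+Q(u,v)\}$. For Corollary \ref{cor:cover}, note that $\Phi\in\mathscr G_2(d)$ for some $d=d(R,\eps)$, and that
\[
\Big|\Phi(B)-\sup_{y\in L}\dist(y,BK)\Big|\le\eps(1+\|B\|).
\]
Theorem \ref{thm:nested} and Gaussian concentration give the claim. \qed

\end{document}
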